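\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=3cm,right=3cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Sakai's theorem for the $p$-Laplacian]{Sakai's theorem for the $p$-Laplacian:\\ critical sets and free boundaries in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $1<p<\infty$ and let $u$ be a $C^1$ function of two variables with $\Delta_pu=1$ wherever $\nabla u\neq0$. We prove that the boundary of $\{\nabla u\ne0\}$ is locally a point, an analytic arc, a pair of tangent analytic arcs or a cusp. For $p=2$ this is Sakai's theorem on Schwarz functions. It follows that the $p$-torsion function of a smooth simply connected domain has finitely many critical points, and that the contact set of the $p$-obstacle problem, with or without a sign condition, has locally finitely many components.
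\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Overview}
Let $D\subseteq\R^2$ be open and $1<p<\infty$. This paper determines the local structure of the set $\Gamma=D\cap\partial\Omega$ for functions $u\in C^1(D)$ satisfying, in the weak sense,
\begin{equation}\label{equation}
\Delta_pu=1\qquad\text{in }\ \Omega=\{x\in D:\nabla u(x)\ne0\}.
\end{equation}
No condition is imposed on $Z=D\setminus\Omega$. Two familiar problems have this form. If the equation holds in the whole of $D$, as it does (up to a sign) for the $p$-torsion function, then $\Gamma$ is the \emph{critical set} of $u$. If $u$ solves the $p$-obstacle problem
\begin{equation}\label{obstacle}
\Delta_pu=\chi_{\{u>0\}},\qquad u\ge0,
\end{equation}
then $\Gamma$ contains the \emph{free boundary}.

For $p=2$ the picture is complete. The function $\bar z-4\,\partial_zu$ is holomorphic in $\Omega$ and equals $\bar z$ on $\Gamma$, so it is a Schwarz function. After the work of Caffarelli and Rivi\`ere \cite{CR} on the obstacle problem, Sakai \cite{S1,S2} proved that a boundary carrying a Schwarz function is made of analytic arcs, with only isolated singularities of a few explicit types. This is much more than the blow-up theory of \cite{C,CKS,CSS} provides. That theory works in every dimension, but does not bound the number of singular points or of components of the contact set. In fact both can be locally infinite when the right hand side is merely smooth \cite{Sch}.

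The mechanism is easiest to see for the critical set of a solution of $\Delta u=1$.
\begin{enumerate}
\item The critical points are the fixed points of the antiholomorphic map $\Phi(x)=x-2\nabla u(x)$.
\item If they accumulate, the holomorphic map $\Phi\circ\Phi$ is the identity. Then $\Phi$ is the Schwarz reflection across an analytic arc.
\end{enumerate}
In particular, the torsion function of a simply connected domain has isolated critical points; see \cite{AM} for this circle of ideas.

For $p\ne2$ the equation loses uniform ellipticity exactly on $\Gamma$. Solutions are not analytic there in general, and no identity principle is available for the second step. As far as we know, the general results in the literature concern only the size of $\Gamma$. The free boundary of \eqref{obstacle} is porous \cite{KKPS} and has locally finite Hausdorff measure of codimension one \cite{LS,CLR}. The regularity theory of \cite{FKR} requires the gradient not to vanish on the free boundary, which excludes every free boundary point of \eqref{obstacle}. The critical set of a solution of $\Delta_pu=1$ has zero Lebesgue measure \cite{DS,Lou}. Planar $p$-harmonic functions have isolated critical points unless they are constant \cite{BI,Man}, but the proof rests on the quasiregularity of the gradient, which fails in the presence of a source. Apart from convex or symmetric situations, it seems to have been unknown whether the $p$-torsion function of a smooth simply connected domain can have infinitely many critical points. The homogeneous planar solutions of $\Delta_pu=1$ were recently classified by Enache \cite{E}.

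\subsection{Main result}
We show that Sakai's classification holds for every $p$. By an analytic arc we mean an embedded real analytic arc with nonvanishing tangent.

\begin{theorem}\label{Mth}
Let $1<p<\infty$ and let $u\in C^1(D)$ satisfy \eqref{equation}. Then every $z\in\Gamma$ has a neighbourhood in which one of the following holds.
\begin{enumerate}
\item \emph{Isolated point:} $Z=\{z\}$.
\item \emph{Regular point:} $\Gamma$ is an analytic arc and $\Omega$ is one of its two sides.
\item \emph{Degenerate arc:} $Z=\Gamma$ is an analytic arc passing through $z$.
\item \emph{Double point:} $\Gamma$ is the union of two analytic arcs which pass through $z$, are tangent there and have no other common point, and $Z$ is the closed region between them.
\item \emph{Cusp:} $\Gamma$ is the union of two arcs issuing from $z$, disjoint and analytic away from $z$ and tangent at $z$ to the same half-line, and $Z$ is the thin closed region between them.
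\end{enumerate}
\end{theorem}

\begin{remark}
A few comments on the statement are in order.
\begin{itemize}
\item We assume nothing on the sign or the growth of $u$, nor on the thickness of $Z$. The function $u$ may take different values at different points of $Z$.
\item By the examples in \cite{Sch}, the right hand side cannot be replaced by an arbitrary positive $C^\infty$ function, even for $p=2$.
\item The radial functions with $|\nabla u|^{p-2}\nabla u=(|x|^2-R^2)\,x/(2|x|^2)$ give case (1) for $R=0$ and case (3) for $R>0$. Making them constant outside the circle $|x|=R$ gives (2), and two externally tangent circles give (4). Cusps are known to occur for $p=2$. We do not study their existence or their precise order for other $p$.
\end{itemize}
\end{remark}

The first application concerns critical points.

\begin{corollary}\label{critical}
The critical set of a weak solution of $-\Delta_pu=1$ in $D$ is a locally finite disjoint union of points and of analytic curves without endpoints in $D$. If $D$ is bounded and simply connected and $u\in C^0(\overline D)$ vanishes on $\partial D$, then all critical points are isolated. If moreover $\partial D$ is of class $C^2$, they are finitely many.
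\end{corollary}

The second one covers \eqref{obstacle}, as well as its version without the sign condition.

\begin{corollary}\label{contact}
Let $u\in C^1(D)$ satisfy $\Delta_pu=1$ outside the contact set $\Lambda=\{u=0,\ \nabla u=0\}$. Near each point of $D\cap\partial\Lambda$, the set $\Lambda$ coincides with $Z$ and has one of the five forms of Theorem \ref{Mth}. In particular, a compact subset of $D$ meets finitely many components of $\Lambda$ and of its interior, and contains finitely many isolated points, double points and cusps.
\end{corollary}

\subsection{Sketch of proof}
The proof combines a reflection with a comparison argument. The reflection is
\[
\Phi(x)=x-2\,|\nabla u(x)|^{p-2}\,\nabla u(x).
\]
It fixes $Z$ and reverses orientation in $\Omega$. Most importantly, it carries solutions to solutions: in the plane, $-\nabla u\circ\Phi^{-1}$ is again locally the gradient of a function whose $p$-Laplacian is $1$. This is an analogue of Bonnet's theorem on parallel surfaces of constant mean curvature. The comparison is the classical fact \cite{HW} that the difference of the gradients of two solutions has negative index at its zeros, as long as the equation is not degenerate there.

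As in \cite{S1}, we begin by counting preimages. This attaches an integer $N(z)\ge0$ to the points of $\Gamma$ and makes blow-up sequences compact. A second family of maps, built from the directional derivatives of $u$, counts the intersections of $\Gamma$ with straight lines. It takes the place of a monotonicity formula, and shows that blow-ups at non-isolated points are one-dimensional. Hence $N\le1$ at such points. If $N=0$, then $\Gamma$ is a Lipschitz graph, and a partial hodograph transform in the spirit of \cite{KN,DaS} shows that it is analytic and determines $\nabla u$.

The main difficulty is to prevent singularities from accumulating at a point with $N=1$. Near such a point the solution and its reflection form a two-valued solution. If the two sheets agree on an open set, we are on a degenerate arc. Otherwise we intersect the two-valued solution with a small translate of itself, as one does to compute the self-intersection of a pseudoholomorphic curve \cite{McD}. The translation is chosen transversal to $\Gamma$, so that no intersection lies at a singular point. All intersections then have negative index, and their number is bounded independently of the translation. Since each singularity creates an intersection, there are finitely many singularities.

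\subsection{Outline of the paper}
Section \ref{sec2} contains the comparison lemmas, the properties of the reflection and the study of Lipschitz boundaries. Theorem \ref{Mth} and its corollaries are proved in Section \ref{sec3}. The Appendix gives an analyticity result for the equation produced by the hodograph transform.

\medskip

\emph{Notations:} We set $q=p/(p-1)$. A \emph{solution} in $D$ is a field $\xi\in C^0(D,\R^2)$ which, in $\Omega=\{\xi\ne0\}$, is locally the gradient of a weak solution of $\Delta_pu=1$. We prove Theorem \ref{Mth} for such fields, with $Z=D\setminus\Omega$ and $\Gamma=D\cap\partial\Omega$. We write $\overline\Omega=\Omega\cup\Gamma$ and
\[
\sigma=|\xi|^{p-2}\xi,\qquad \eta=x-\sigma,\qquad \Phi=x-2\sigma,\qquad
A=|\xi|^{p-2}\Big(I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2}\Big),
\]
so that $D\sigma=A\,D\xi$ and $\Div\sigma=1$ in $\Omega$. Indices attached to $\xi$ are inherited by all these objects. The Brouwer degree is denoted by $\deg$. The \emph{index} of a map at a point which is isolated in its fibre is its local degree there.

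\section{Preliminaries}\label{sec2}

By \cite{DiB,T} and classical elliptic regularity, a solution is real analytic in $\Omega$. The class of solutions is preserved by rigid motions, by the rescalings $\sigma\mapsto\sigma(r\,\cdot)/r$ and by locally uniform limits. It is also preserved if $\xi$ is replaced by $0$ on some of the components of $\Omega$.

\subsection{Comparison of two solutions}
The first lemma is the analytic case of \cite{HW}.

\begin{lemma}\label{hw}
Let $\xi^1,\xi^2$ be solutions which do not coincide near $x_0$, with $\xi^1(x_0)=\xi^2(x_0)\ne0$. Then $x_0$ is an isolated zero of $\xi^1-\xi^2$ and of $\sigma^1-\sigma^2$, with the same index $-m\le-1$. The differential of $\sigma^1-\sigma^2$ is invertible in a punctured neighbourhood of $x_0$, and it is invertible at $x_0$ if and only if $m=1$.
\end{lemma}

\begin{proof}
Let $x_0=0$ and $A_0=A^1(0)$. There are $m\ge1$ and a nonzero homogeneous polynomial $P$ of degree $m+1$ such that
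\[
\xi^1-\xi^2=\nabla P+O(|x|^{m+1}),\qquad \sigma^1-\sigma^2=A_0\nabla P+O(|x|^{m+1}).
\]
Taking the divergence gives $\Div(A_0\nabla P)=0$. Hence $P$ becomes $\operatorname{Re}(x_1+ix_2)^{m+1}$ after a linear change of variables, and all the assertions follow.
\end{proof}

A contact at a common critical point is also stable under translations.

\begin{lemma}\label{stable}
Let $v_1,v_2$ be weak solutions of $\Delta_pv=1$ in a disc $B$. Assume that their critical sets are totally disconnected and that $\nabla v_1$, $\nabla v_2$ agree on no nonempty open set. Let $z$ be a common critical point and $V$ a neighbourhood of $z$. Then, for every small $c\in\R^2$, the field $X_c=\nabla v_1-\nabla v_2(\cdot-c)$ has a zero in $V$.
\end{lemma}

\begin{proof}
Fix a disc $B'\Subset B$ containing $z$. For small $c$ we have
\begin{equation}\label{sign}
\deg(X_c,W,0)\le0\qquad\text{for every open $W\Subset B'$ with $X_c\ne0$ on $\partial W$.}
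\end{equation}
Indeed, solve $\Div\big((\eps+|\nabla v|^2)^{(p-2)/2}\nabla v\big)=1$ in $B'$ with the boundary values of $v_1$ and of $v_2(\cdot-c)$. The solutions are analytic, and converge to these two functions in $C^1_{\rm loc}(B')$ as $\eps\downarrow0$ by the estimates of \cite{DiB,T}. The proof of Lemma \ref{hw} applies to them at every point, which gives \eqref{sign}.

By Lemma \ref{hw}, the zeros of $X_0$ which are not critical for $v_1$ are isolated. So the zero set of $X_0$ is totally disconnected, and we may suppose that $V\Subset B'$ is open with $X_0\ne0$ on $\partial V$. Take $\delta>0$ so small that $B_\delta(z)\subseteq V$ and that, for $|c|<2\delta$, \eqref{sign} holds and $X_c\ne0$ on $\partial V$. Then $\deg(X_c,V,0)$ is the same for all these $c$, and it suffices to show that it is negative for one of them.

Let $\kappa>0$ be a small regular value of both $|\nabla v_1|$ and $|\nabla v_2|$. As the critical sets are totally disconnected, the component of $\{|\nabla v_i|<\kappa\}$ containing $z$ has compact closure in $B_\delta(z)$. Its outer boundary is a Jordan curve $C_i$ around $z$, and $\nabla v_i(C_i)$ is a closed connected subset of the circle of radius $\kappa$. This subset spans an angle of at least $\pi$. Otherwise $\nabla v_i\cdot e>0$ on $C_i$ for some unit vector $e$, so that $v_i(\cdot+he)\ge v_i+ah$ on $C_i$ for some $a>0$ and all small $h>0$. The weak comparison principle extends this inequality inside $C_i$, contradicting $\nabla v_i(z)=0$.

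The two subsets therefore intersect: $\nabla v_1(y_1)=\nabla v_2(y_2)\ne0$ for some $y_i\in C_i$. Put $c=y_1-y_2$. If $X_c$ vanished near $y_1$, by analytic continuation it would vanish on the connected dense set $B'\cap\{\nabla v_1\ne0\}$, hence on $\partial V$. So $y_1$ is an isolated zero of negative index. Applying \eqref{sign} to $V$ minus a small closed disc around $y_1$, we get $\deg(X_c,V,0)\le-1$.
\end{proof}

\subsection{The reflection}

\begin{lemma}\label{reflection}
Let $\xi$ be a solution in $D$ and $G$ a component of $\Omega$.
\begin{enumerate}
\item In $G$ we have $|D\Phi|^2\le-K\det D\Phi$, with $K=K(p)$.
\item If $\Phi$ is a constant $c$ on $G$, then $D\cap\partial G\subseteq\{c\}$. Otherwise $\Phi|_G$ is open, has discrete fibres and has negative index at every point. The index is $-1$ exactly where $D\Phi$ is invertible, and the remaining points are isolated.
\item If $\Psi$ is a smooth local inverse of $\Phi|_G$, then $\tilde\xi=-\xi\circ\Psi$ is a solution and $\tilde\Phi=\Psi$.
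\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $D\Phi=I-2A\,D\xi$ has trace zero, and it is conjugate through $A^{1/2}$ to a symmetric matrix. The ratio of the eigenvalues of $A$ depends only on $p$, so (1) follows.

The first claim in (2) holds because $\Phi$ is the identity on $Z$. For the others, fix $x_0\in G$ and let $\sigma^0(x)=(x-\Phi(x_0))/2$. This field comes from a radial solution, $\sigma^0(x_0)=\sigma(x_0)$, and $\Phi-\Phi(x_0)=2(\sigma^0-\sigma)$. So Lemma \ref{hw} applies.

In (3) we have $\tilde\sigma(y)=-\sigma(\Psi(y))=(y-\Psi(y))/2$. The inverse of a traceless $2\times2$ matrix is traceless, hence $\Div\tilde\sigma=1$. The form $\tilde\xi\cdot dy$ is closed, since its pull-back under $\Phi$ is
\[
-\xi\cdot dx+2\,\xi\cdot d\sigma=d\Big(-u+\frac2q\,|\sigma|^q\Big).\qedhere
\]
\end{proof}

Let $n(V,y)$ be the number of points of $V\cap\Omega\cap\Phi^{-1}(y)$, each counted with the absolute value of its index. If $V\Subset D$ is a disc and $y\in V\setminus(\Gamma\cup\Phi(\partial V))$, then Lemma \ref{reflection}\,(2) shows that $y$ has finitely many preimages in $V$, and
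\begin{equation}\label{degree}
\deg(\Phi,V,y)=\chi_{\Int Z}(y)-n(V,y).
\end{equation}
A first consequence is the nondegeneracy estimate
\[
\max_{\partial B_r(x)}|\sigma|\ge r/2\qquad\text{whenever }x\in\Omega,\ B_r(x)\Subset D,
\]
because otherwise $\deg(\Phi,B_r(x),x)=1$. In particular, for solutions $\xi_k\to\xi$ locally uniformly in $D$,
\begin{equation}\label{nondeg}
x_k\in\overline\Omega_k,\quad x_k\to x\in D\qquad\Longrightarrow\qquad x\in\overline\Omega.
\end{equation}

\begin{lemma}\label{valence}
Let $D$ be a disc and let $Z$ have more than one point. Then each $z\in\Gamma$ is isolated in $\Phi^{-1}(z)$. Denote by $-N(z)$ the index of $\Phi$ at $z$. Then $N(z)\ge0$, and for every small disc $V$ centred at $z$ and all $y$ close enough to $z$,
\begin{equation}\label{count}
n(V,y)=\begin{cases}
N(z)&\text{if }y\in\Omega,\\
N(z)+1&\text{if }y\in\Int Z,\\
N(z)-N(y)&\text{if }y\in\Gamma.
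\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
A punctured disc is connected, so by Lemma \ref{reflection}\,(2) the map $\Phi$ is constant on no component of $\Omega$. Thus $\Phi^{-1}(z)$ is countable, and there is a disc $V$ centred at $z$ with $z\notin\Phi(\partial V)$. Near $z$, $\deg(\Phi,V,\cdot)$ is a constant $-N$. By \eqref{degree}, $n(V,y)=N$ for $y\in\Omega$ and $n(V,y)=N+1$ for $y\in\Int Z$. In particular $N\ge0$.

Preimages in $\Omega$ persist when $y$ is perturbed, hence $n(V,y)\le N$ for $y\in\Gamma$ near $z$. So these points have finite fibres in $V$, and additivity of the degree gives $n(V,y)=N-N(y)$. Finally, $N=N(z)$ as soon as $\overline V\cap\Phi^{-1}(z)=\{z\}$.
\end{proof}

Notice that, by \eqref{count},
\begin{equation}\label{Nzero}
\text{if $N(z)=0$, then $\Phi$ sends the points of $\Omega$ close to $z$ into $\Int Z$.}
\end{equation}

\begin{lemma}\label{compact}
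Let $\xi_k$ be solutions in $B_{R_k}$, with $R_k\to\infty$. Suppose that $\Phi_k\ne0$ away from the origin, that the fibres of the maps $\Phi_k$ have at most $L$ points, and that $Z_k\cap\partial B_1\ne\emptyset$. Then a subsequence converges locally uniformly in $\R^2\setminus\{0\}$.
\end{lemma}

\begin{proof}
We first show that the $\Phi_k$ are equicontinuous, as maps into the Riemann sphere, at every $x\ne0$. By Lemma \ref{reflection}\,(1) and the area formula,
\[
\int_{\Omega_k}\frac{|D\Phi_k|^2}{(1+|\Phi_k|^2)^2}\,dx\le\pi KL .
\]
Hence for small $\delta$ there is a disc $V=B_t(x)$, with $t\in(\delta,\sqrt\delta)$, such that $\Phi_k(\partial V\cap\Omega_k)$ has spherical length at most $C|\log\delta|^{-1/2}$. On the rest of $\partial V$ the map $\Phi_k$ is the identity. So $\Phi_k(\partial V)$ lies in a closed spherical cap $\Sigma$ of radius $C|\log\delta|^{-1/2}$.

The degree $\deg(\Phi_k,V,\cdot)$ is constant outside $\Sigma$. It is zero there, because $\Sigma$ misses $0$ or $\infty$, and $0\notin\Phi_k(\overline V)$. The preimages in $V$ of a point outside $\overline V$ all have negative index. Therefore the connected set $\Phi_k(V)$ is contained in $\Sigma\cup\overline V$, and it has small spherical diameter.

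Let $\Phi_\infty$ be the limit of a subsequence. If $\Phi_\infty(x)=\infty$, a fixed disc around $x$ lies in $\Omega_k$ for large $k$. There the maps $1/\overline{\Phi_k}$ are uniformly quasiregular, bounded and without zeros. By Hurwitz's theorem for quasiregular maps \cite{AIM}, their limit vanishes identically. So $\{\Phi_\infty=\infty\}$ is open and closed in $\R^2\setminus\{0\}$. It is empty, because $\Phi_\infty$ has a fixed point on $\partial B_1$.
\end{proof}

\subsection{Hodograph maps}
Given a unit vector $e$, let $(e',e)$ be a positively oriented orthonormal basis, and set
\[
f_e=(\eta\cdot e',\ \xi\cdot e).
\]
On $Z$ we have $f_e(x)=(x\cdot e',0)$, which lies on the \emph{axis} $\R\times\{0\}$. We say that $\xi$ is \emph{flat along $e$ at $z$} if $\sigma(x)=((x-z)\cdot e')\,e'$ in a half-disc centred at $z$ whose diameter is parallel to $e$. By analytic continuation, the same formula then holds in a whole component of $D\setminus(z+\R e)$, and this set is a component of $\Omega$.

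\begin{lemma}\label{hodograph}
Let $D$ be a disc, $Z\ne\emptyset$, and let $G$ be a component of $\Omega$. If $\xi\cdot e$ is constant on $G$, then $\sigma=(x\cdot e'-a)\,e'$ in $G$ for some $a\in\R$, and $G$ is one of the two components of $D\setminus\{x\cdot e'=a\}$. Otherwise $f_e|_G$ is open, has discrete fibres and has positive index at every point. In this case the critical points of $\xi\cdot e$ in $G$ are isolated, and $Df_e$ is invertible wherever the index is $1$.
\end{lemma}

\begin{proof}
Let $e=e_2$ and $f_e=(s,t)$. If $t$ is constant on $G$, it is zero, since $D\cap\partial G\ne\emptyset$. The equation then gives $\sigma=(x_1-a,0)$, and this determines $G$. In general, $\Div\sigma=1$ yields
\[
A\nabla t=\partial_2\sigma=(-\partial_2s,\ \partial_1s).
\]
Suppose that $t$ is not constant and let $x_0\in G$. The lowest order terms of $f_e-f_e(x_0)$ solve this Cauchy--Riemann system with $A$ frozen at $x_0$. Up to orientation preserving linear changes of variables in the source and in the target, they have the form $(x_1+ix_2)^m$ with $m\ge1$. This proves the remaining claims.
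\end{proof}

In the next two statements $\gamma=\{x_2=g(x_1)\}$ is a graph with $\operatorname{Lip}g\le1/2$, and $H^+$, $H^-$ are the open regions above and below it. We consider solutions in a disc $D$ such that
\begin{equation}\label{oneside}
\Omega\subseteq H^+,\qquad\emptyset\ne\gamma\cap D\subseteq\Gamma.
\end{equation}

\begin{lemma}\label{side}
Under \eqref{oneside}, $N$ vanishes at some point of $\gamma\cap D$. Near any such point, $\Omega=H^+$ and $\Phi(H^+)\subseteq H^-$.
\end{lemma}

\begin{proof}
Let $z$ minimise $N$ on $\gamma\cap D$. By \eqref{count}, the points of $\gamma$ near $z$ have no preimage in $\Omega$ near $z$. So for a small disc $V$ centred at $z$, the connected set $\Phi(V\cap H^+)$ misses $\gamma$. If it were contained in $H^+$, the degree of $\Phi$ in $V$ at the points of $H^-$ close to $z$ would be $1$, against $N(z)\ge0$. Hence it is contained in $H^-$. It follows that $\Phi$ has no fixed point in $V\cap H^+$, and that $\Phi(V)$ misses $H^+$. The latter gives $N(z)=0$.
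\end{proof}

\begin{proposition}\label{analytic}
There is $\eps_0=\eps_0(p)\in(0,1/4]$ with the following property. Assume \eqref{oneside} with $\operatorname{Lip}g\le\eps_0$, and let $z\in\gamma\cap D$ satisfy $N(z)=0$. Then, near $z$, the curve $\gamma$ is analytic and $\sigma$ is of class $C^1$ in $H^+\cup\gamma$, with
\begin{equation}\label{Dsigma}
D\sigma=\nu\otimes\nu\quad\text{on }\gamma,
\end{equation}
where $\nu$ is the unit normal. Two solutions satisfying these assumptions with the same $\gamma$ and $z$ coincide near $z$.
\end{proposition}

\begin{proof}
Let $d=\dist(\cdot,\gamma)$. We claim that $|\sigma|\le C_0\,d$ in some neighbourhood of $z$, with $C_0=C_0(p)\ge1$, whenever $\operatorname{Lip}g\le1/2$. If not, there are configurations $(\xi_k,\gamma_k,z_k)$ and points $x_k$, as close to $z_k$ as we wish, with $|\sigma_k(x_k)|>k\,d_k(x_k)$. Place the origin at a point of $\gamma_k$ nearest to $x_k$, and rescale so that $|x_k|=1$. By \eqref{count}, Lemma \ref{compact} applies with $L=2$. So the rescaled $\sigma_k$ are bounded on $\partial B_1$, a contradiction.

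Take $\eps_0=1/(4C_0)$. For $x\in H^+$ near $z$ we have $\Phi(x)\in H^-$, so that
\[
2\sigma_2>x_2-g(x_1-2\sigma_1)\ge d-2\eps_0C_0\,d=d/2.
\]
Thus $\xi_2>0$, and $\theta=\xi_1/\xi_2$ is bounded.

Let $z=0$, write $f_{e_2}=(s,t)=(\eta_1,\xi_2)$, and let $U=\{|x_1|<\delta,\ 0<x_2-g(x_1)<\delta\}$ with $\delta$ small. The bottom of $U$ is mapped monotonically onto $[-\delta,\delta]\times\{0\}$, and the rest of $\partial U$ is mapped into $\{t>0\}$. So $f_{e_2}$ has degree $1$ in $U$ at the points of a small upper half-disc centred at $0$. By Lemma \ref{hodograph}, $(s,t)$ are analytic coordinates in $H^+$ near $0$, and $x(s,t)\to(s,g(s))$ as $t\downarrow0$.

The form $\xi\cdot d\eta=d(u-|\sigma|^q/q)$ is closed. Moreover $\det D\eta=\det D\sigma=\det A\,\det D\xi$, because $D\sigma$ has trace $1$. In the new coordinates these two facts read
\begin{equation}\label{system}
\partial_s\eta_2=-\partial_t\xi_1,\qquad \partial_t\eta_2=(p-1)\,|\xi|^{2p-4}\,\partial_s\xi_1.
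\end{equation}
Substitute $\xi_1=t\,\theta$ and $\tau=t^{p-1}$. Then \eqref{system} becomes
\begin{equation}\label{system2}
\partial_s\eta_2=-\theta-(p-1)\,\tau\,\theta_\tau,\qquad \partial_\tau\eta_2=\tau\,(1+\theta^2)^{p-2}\,\theta_s,
\end{equation}
and eliminating $\eta_2$ we obtain
\begin{equation}\label{theta}
\theta_{\tau\tau}+\frac q\tau\,\theta_\tau+\big(b(\theta)\big)_{ss}=0,\qquad b(\theta)=\frac1{p-1}\int_0^\theta(1+r^2)^{p-2}\,dr.
\end{equation}
By Lemma \ref{app}, near the origin $\theta$ is $C^1$ up to $\tau=0$, its trace is analytic, and it is determined by this trace. Since $\eta_2(s,0)=g(s)$, \eqref{system2} gives $g'=-\theta(\cdot,0)$. Hence $g$ is analytic, and it determines $\theta$ and $\eta_2$. It therefore determines the $C^1$ functions
\[
\sigma=\tau\,(1+\theta^2)^{(p-2)/2}\,(\theta,1),\qquad x=(s,\eta_2)+\sigma
\]
of $(s,\tau)$, which proves uniqueness. At $\tau=0$ we have $x_s=(1,g')$ and $\sigma_s=0$, while $x_\tau=\sigma_\tau$ is a nonzero multiple of $\nu$. This gives the $C^1$ regularity of $\sigma$ as a function of $x$, together with \eqref{Dsigma}.
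\end{proof}

\begin{corollary}\label{segment}
Let $I\subseteq Z$ be a segment parallel to $e$, and let $H$ be an open half-plane with $I\subseteq\partial H$. If $I\subseteq\partial(\Omega\cap H)$, then $\xi$ is flat along $e$ at some point of $I$, on the side of $H$.
\end{corollary}

\begin{proof}
Near an interior point of $I$, the field $\xi\chi_H$ is a solution satisfying \eqref{oneside} in suitable coordinates. At a point given by Lemma \ref{side}, Proposition \ref{analytic} identifies it with the one-dimensional solution supported in $H$.
\end{proof}

The last lemma of this section extends the openness of $f_e$ to the points of $\Gamma$. Let $w$ be a point of the axis, and call a disc $V\Subset D$ \emph{admissible} if $w\notin f_e(\partial V\cap\overline\Omega)$. Since $f_e(Z)$ lies on the axis, $\deg(f_e,V,\cdot)$ is then constant on a small open upper half-disc centred at $w$, and also on the corresponding lower half-disc. We denote these two constants by $\mu^+(V)$ and $\mu^-(V)$.

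\begin{lemma}\label{lines}
Let $z\in\Gamma$ and $w=f_e(z)$. If $\xi$ is not flat along $e$ at $z$, then $z$ is isolated in $\overline\Omega\cap f_e^{-1}(w)$. Moreover, every small disc $V$ centred at $z$ satisfies $\mu^\pm(V)\ge0$ and $\mu^+(V)+\mu^-(V)\ge1$.
\end{lemma}

\begin{proof}
We may suppose that $D$ is a disc. By Lemma \ref{hodograph}, $\xi\cdot e$ is constant on at most two components of $\Omega$, and $z$ is not in their closure. After shrinking $D$ there are no such components. Then $\mu^\pm(V)$ count preimages in $V\cap\Omega$, with positive multiplicities.

Let $\ell=z+\R e$. The set $\Gamma\cap\ell$ contains no segment. Otherwise a subsegment would be approached by $\Omega$ from one fixed side of $\ell$, and Corollary \ref{segment} would give a component on which $\xi\cdot e=0$. Hence $F=\overline\Omega\cap f_e^{-1}(w)$ is the union of a closed nowhere dense subset of $\ell$ and of a discrete subset of $\Omega$. By Baire's theorem, each $x\in F$ is the centre of arbitrarily small admissible discs $V$. Each of them has $\mu^+(V)+\mu^-(V)\ge1$, because $\xi\cdot e\ne0$ at points arbitrarily close to $x$. Taking disjoint discs, we see that an admissible disc $V_0$ contains at most $\mu^+(V_0)+\mu^-(V_0)$ points of $F$.
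\end{proof}

\section{Proof of the main theorem and of the corollaries}\label{sec3}

If $z$ is isolated in $\Gamma$, a punctured disc around $z$ lies in $\Omega$, which is case (1) of Theorem \ref{Mth}. From now on $z=0$ is a non-isolated point of $\Gamma$ and $D$ is a disc, so that $N$ is defined on $\Gamma$.

\begin{proposition}\label{blowup}
There are $r_k\downarrow0$ and a unit vector $\nu$ such that $\sigma_k=\sigma(r_k\,\cdot)/r_k$ converges locally uniformly in $\R^2\setminus\{0\}$ to
\[
\text{either}\quad(x\cdot\nu)_+\,\nu\qquad\text{or}\quad(x\cdot\nu)\,\nu.
\]
In the first case $N(0)=0$, and in the second $N(0)=1$.
\end{proposition}

\begin{proof}
Choose $r_k\downarrow0$ with $\Gamma\cap\partial B_{r_k}\ne\emptyset$. By Lemmas \ref{valence} and \ref{compact}, a subsequence converges to a solution $\xi_\infty$ in $\R^2\setminus\{0\}$. By \eqref{nondeg}, $\Gamma_\infty\ne\emptyset$. Let $x_0\in\Gamma_\infty$ and $e=x_0/|x_0|$, so that $f_{\infty,e}(x_0)=0$. We claim that $\xi_\infty$ is flat along $e$ at $x_0$.

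Suppose not. Lemma \ref{lines} provides a disc $V\Subset\R^2\setminus\{0\}$ and a number $\delta>0$ such that $|f_{\infty,e}|\ge2\delta$ on $\partial V\cap\overline\Omega_\infty$, and such that $f_{\infty,e}$ has positive degree in $V$ at the points of a component $P$ of $B_\delta$ minus the axis. By \eqref{nondeg}, $|f_{k,e}|\ge\delta$ on $\partial V\cap\overline\Omega_k$ for large $k$. So $f_{k,e}(\partial V)$ misses $P$, and $f_{k,e}$ also has positive degree there. Thus $P\subseteq f_{k,e}(V\cap\Omega_k)$, and $f_{k,e}$ has a zero in $\overline V\cap\overline\Omega_k$. Scaling back, $0$ is not isolated in $\overline\Omega\cap f_e^{-1}(0)$. By Lemma \ref{lines}, $\xi$ is flat along $e$ at $0$. But then $\xi_\infty$ is flat along $e$ at $x_0$, a contradiction.

Each point of $\Gamma_\infty$ thus lies on a line through $0$ which bounds a half-plane component of $\Omega_\infty$. Distinct components are disjoint, so there is only one such line $\{x\cdot\nu=0\}$, and $\sigma_\infty=(x\cdot\nu)\,\nu$ on one side of it. The other side lies either in $Z_\infty$ or in $\Omega_\infty$. In the latter case Corollary \ref{segment} gives the same formula there. Finally, $-N(0)$ is the winding number of $\Phi_\infty|_{\partial B_1}$ around $0$, which is $0$ in the first case and $-1$ in the second.
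\end{proof}

We fix coordinates in which $\nu=e_2$. For $\eps\in(0,1/2)$, let $\E_\eps$ be the set of unit vectors $e$ with $e\cdot e_2\ge\eps$.

\begin{lemma}\label{injective}
For every $\eps$ there is $\rho>0$ such that the following hold for all $e\in\E_\eps$.
\begin{enumerate}
\item The field $\xi$ is flat along $e$ at no point of $B_\rho$.
\item The map $f_e$ is injective on $B_\rho\cap\{\xi\cdot e\ne0\}$.
\item A line parallel to $e$ contains at most $N(0)+1$ points of $\Gamma\cap B_\rho$.
\end{enumerate}
Moreover, if $y,y'\in\Gamma\cap B_\rho$ and $N(y)=1$, then
\begin{equation}\label{cone}
|y_2'-y_2|\le\eps\,|y'-y|.
\end{equation}
\end{lemma}

\begin{proof}
On $\overline\Omega_\infty$ we have $f_{\infty,e}(x)=(e\cdot e_2)\,(x_1,|x_2|^{q-2}x_2)$. So there is $\delta>0$ such that $|f_{\infty,e}|\ge2\delta$ on $\partial B_1\cap\overline\Omega_\infty$ for all $e\in\E_\eps$. The degree of $f_{\infty,e}$ in $B_1$ is $1$ on the upper half of $B_\delta$ and $N(0)$ on the lower half. As in the previous proof, we can fix a large $k$ such that $f_{k,e}$ has the same degrees for all $e\in\E_\eps$. We can also require that $\xi_k\cdot e\ne0$ on $\Omega_k\cap\partial B_1\cap\{|x_2|\ge1/2\}$. Choose $\rho\le r_k/2$ such that $f_{k,e}(B_{\rho/r_k})\subseteq B_\delta$ for all $e$.

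Flatness at a point of $B_\rho$ would make $\xi_k\cdot e$ vanish on an arc of $\Omega_k\cap\partial B_1$ of length at least $2\pi/3$. This is impossible, so (1) holds. Off the axis, the degrees count preimages with positive multiplicities. This gives (2), and also shows that $\xi\cdot e\ge0$ in $B_\rho$ if $N(0)=0$. The points of $\Gamma\cap B_\rho$ on a line parallel to $e$ have a common image $w$. By Lemma \ref{lines}, the image of any neighbourhood of each of them contains an upper or a lower half-disc centred at $w$. Hence (3) follows from (2).

Let now $N(y)=1$. For all $e\in\E_\eps$, with at most one exception, $\xi\cdot e$ takes both signs in every neighbourhood of $y$. If $y$ is not isolated in $\Gamma$, this follows from Proposition \ref{blowup} applied at $y$. If $y$ is isolated and $V$ is a small disc around it, then $f_e(y)\notin f_e(\partial V)$, so $\mu^+(V)=\mu^-(V)$, and both are positive by Lemma \ref{lines}.

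Suppose that \eqref{cone} fails. Then $y'-y$ is parallel to an interior direction $e$ of $\E_\eps$, and $f_e(y)=f_e(y')=:w$. Let $V$ be a small disc around $y'$, with $y\notin\overline V$. By Lemma \ref{lines} and the stability of the degree, there is an upper or lower half-disc $P$ centred at $w$ such that $P\subseteq f_{\tilde e}(V)$ for all $\tilde e$ close to $e$. For a non-exceptional $\tilde e$ close to $e$, there are points arbitrarily near $y$ which $f_{\tilde e}$ also sends into $P$. This contradicts (2).
\end{proof}

\begin{proposition}\label{regular}
Every $y\in\Gamma$ with $N(y)=0$ is a regular point. Near $y$, $\sigma$ is $C^1$ in $\overline\Omega$ and satisfies \eqref{Dsigma} on $\Gamma$.
\end{proposition}

\begin{proof}
By \eqref{Nzero}, $y$ is in the closure of $\Int Z$. So it is not isolated in $\Gamma$, and we may take $y=0$. By Lemma \ref{injective}\,(3) with $\eps=\eps_0/2$, the set $\Gamma\cap B_\rho$ is contained in a graph $\gamma$ with Lipschitz constant $\eps_0$. Each of the two components of $B_\rho\setminus\gamma$ lies either in $\Omega$ or in $\Int Z$, and both possibilities occur. Hence $\Gamma=\gamma$ in $B_\rho$, and Proposition \ref{analytic} applies.
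\end{proof}

\begin{proof}[Proof of Theorem \ref{Mth}]
It remains to treat a non-isolated point $z=0$ with $N(0)=1$. Let $\eps=\eps_0/2$ and let $\rho$ be as in Lemma \ref{injective}, small enough for Lemma \ref{valence} to apply with $V=B_\rho$. Choose $\rho'<\rho$ such that \eqref{count} holds in $B_{\rho'}$ and $\Phi(B_{\rho'})\subseteq B_\rho$. Let
\[
S=\{y\in\Gamma\cap B_{\rho'}:N(y)=1\}.
\]
By \eqref{count}, $S$ is relatively closed and $N=0$ at the other points of $\Gamma\cap B_{\rho'}$, which are therefore regular. By \eqref{cone}, $S$ is contained in a graph $\gamma$ through $0$ with Lipschitz constant $\eps_0$. The two sectors forming $B_\rho\cap\{|x_2|>\eps|x|\}$ miss $\Gamma$ by \eqref{cone}, and they meet $\Omega$ by Proposition \ref{blowup}. Thus
\begin{equation}\label{thin}
Z\cap B_\rho\subseteq\{|x_2|\le\eps|x|\}.
\end{equation}
The same inclusion holds for every smaller $\eps$, in a smaller disc. We distinguish two cases:
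\begin{enumerate}
\item[(A)] $\Phi\circ\Phi$ is the identity on some nonempty open subset of $\Omega\cap B_{\rho'}$;
\item[(B)] there is no such subset.
\end{enumerate}

\smallskip
\emph{Case} (A). The equality $\Phi(\Phi(x))=x$ means that $\xi(\Phi(x))=-\xi(x)$. For $x\in\Omega$ it forces $\Phi(x)\in\Omega$, so that $\Phi\circ\Phi$ is analytic near $x$. The identity therefore propagates to a whole component $G$ of $\Omega\cap B_{\rho'}$, and $\Phi(G)\subseteq\Omega$. By \eqref{Nzero}, $\partial G\cap B_{\rho'}\subseteq S\subseteq\gamma$. Hence $G$ contains one side of $\gamma$ in $B_{\rho'}$. By Proposition \ref{blowup}, the open set $\Phi(G)$ meets the other side, and $\Phi\circ\Phi$ is the identity on $\Phi(G)$ too. Repeating the argument, we find that $Z\cap B_{\rho'}\subseteq\gamma$ and that $\Phi\circ\Phi$ is the identity in $B_{\rho'}$.

Suppose that $\xi_2(x)=0$ at some $x\in\Omega\cap B_{\rho'}$, and let $x'=\Phi(x)\ne x$. Then $x'\in\Omega$, $\xi_2(x')=0$ and $\eta(x)=\eta(x')=(x+x')/2$. So $f_{e_2}(x)=f_{e_2}(x')$. Since $f_{e_2}$ is open in $\Omega\cap B_\rho$, this contradicts Lemma \ref{injective}\,(2). Thus $\xi_2$ vanishes only on $Z$. By Proposition \ref{blowup}, $\xi_2$ changes sign in $B_{\rho'}$ along every vertical line close to $0$. It follows that $Z=\gamma$ near $0$. The restriction of $\xi$ to one side of $\gamma$ has a one-sided blow-up, so $N(0)=0$ for this restriction. By Proposition \ref{regular}, $\gamma$ is analytic near $0$, and we have a degenerate arc.

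\smallskip
\emph{Case} (B). We proceed in four steps.

\emph{Step 1: $S$ contains no arc.} Near an interior point $y$ of such an arc we would have $\Gamma=\gamma$, by \eqref{cone}. By Proposition \ref{blowup} at $y$, both sides would lie in $\Omega$, and the restrictions $\xi^\pm$ of $\xi$ to the two sides would have $N^\pm(y)=0$. By \eqref{count}, $\Phi^+$ has a smooth inverse $\Psi$ from the lower side to the upper side near $y$, which tends to the identity on $\gamma$. By Lemma \ref{reflection}\,(3), the field $-\xi^+\circ\Psi$, extended by zero, is a solution. Its reflection is $\Psi$ on the lower side, so it also has $N=0$ at $y$. By Proposition \ref{analytic} it coincides with $\xi^-$ near $y$. This is case (A), which we have excluded. So $S$ is nowhere dense in $\gamma$.

\smallskip
\emph{Step 2: the two-valued solution.} For $y\in B_{\rho'}$, list the preimages of $y$ in $\Omega\cap B_\rho$ with their multiplicities. Add the point $\Phi(y)$ once if $y\in\Omega$, and $1+N(y)$ times if $y\in\Gamma$. By \eqref{count}, the result is always an unordered pair $\{x^1,x^2\}$. It depends continuously on $y$: preimages in $\Omega$ persist with their multiplicity, and at points of $\Gamma$ Lemma \ref{valence} accounts for the remaining elements. Define
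\[
\sigma^i(y)=\frac{y-x^i}{2},\qquad i=1,2.
\]
This equals $-\sigma(x^i)$ when $x^i$ is a preimage, and $\sigma(y)$ when $x^i=\Phi(y)$. Both values vanish on $S$, exactly one vanishes on $\Gamma\setminus S$, and neither vanishes outside $\Gamma$.

Let $\B\subseteq\Int Z$ be the countable set of points with a double preimage. Outside $S\cup\B$, the pair splits locally into two $C^1$ sheets. Where a sheet is not zero, it comes from a solution, by Lemma \ref{reflection}\,(3). A sheet vanishing on a regular arc is $\sigma$ on one side and its reflection on the other. On the arc $D\Phi=I-2\,\nu\otimes\nu$ is its own inverse, so this sheet is indeed $C^1$, with differential $\nu\otimes\nu$ there.

Identify $\R^2$ with $\mathbb C$. For $e\in\E_\eps$, the function
\[
J_e=-(\sigma^1-\sigma^2)^2\,\partial_e\sigma^1\,\partial_e\sigma^2
\]
is well defined and continuous outside $S\cup\B$. It has countably many zeros. Indeed, the first factor vanishes only at the points of $\Omega$ fixed by $\Phi\circ\Phi$, and these are isolated by (B) and Lemma \ref{hw}. Where $\sigma^i\ne0$ we have $\partial_e\sigma^i=A^i\nabla(\xi^i\cdot e)$, and $\xi^i\cdot e$ is $\pm\,\xi\cdot e$ composed with a local diffeomorphism. Its critical points are isolated, by Lemmas \ref{hodograph} and \ref{injective}\,(1). Where $\sigma^i=0$ we have $\partial_e\sigma^i=(\nu\cdot e)\,\nu$. This has isolated zeros on the analytic arc, by Lemma \ref{injective}\,(3).

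\smallskip
\emph{Step 3: intersections with a translate.} For small $c\in\R^2$, consider the continuous function
\[
R_c(y)=\prod_{i,j=1}^2\big(\sigma^i(y)-\sigma^j(y-c)\big).
\]
Fix a countable dense set $\mathcal D\subseteq B_{\rho'}\setminus\Gamma$. Almost every $c$ has the following two properties.
\begin{enumerate}
\item[(i)] $R_c$ has no zero in $\mathcal D\cup\B\cup(\B+c)$.
\item[(ii)] The arcs of $\Gamma\setminus S$ meet their translates by $c$ transversally.
\end{enumerate}
Property (i) holds because the nonzero level sets of the sheets have measure zero, the sheets being analytic there with divergence $1$. Property (ii) is Sard's theorem. By Fubini's theorem we can fix an interior direction $e$ of $\E_\eps$ such that $c=\lambda e$ satisfies (i) and (ii) for almost every small $\lambda>0$. We call these values of $\lambda$ good.

For good $\lambda$, every zero $y$ of $R_{\lambda e}$ is isolated and has negative index. To see this, note first that neither $y$ nor $y-\lambda e$ is in $S$. If one of them were, the other would be outside $\Gamma$ by \eqref{cone}, and no factor would vanish. By (i), neither is in $\B$. So near $y$ the function $R_{\lambda e}$ is a product of four single-valued factors, and its index is the sum of theirs. Consider a factor vanishing at $y$. If the common value of the two sheets is not zero, Lemma \ref{hw} applies, since (i) prevents the factor from vanishing identically. If the common value is zero, the differential of the factor is $\nu\otimes\nu-\nu'\otimes\nu'$, with $\nu'\ne\pm\nu$ by (ii). This matrix has negative determinant.

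By Steps 1 and 2 and Baire's theorem, there is a disc $U\Subset B_{\rho'}$ centred at $0$ whose boundary avoids $S$, $\B$ and the zeros of $J_e$. On $\partial U$ we have $\lambda^{-2}R_{\lambda e}\to J_e$ uniformly as $\lambda\downarrow0$. With $M=-\deg(R_{\lambda e},U,0)$, which is thus independent of small $\lambda$, we conclude that
\begin{equation}\label{bound}
R_{\lambda e}\ \text{ has at most $M$ zeros in $U$, for every small good $\lambda$.}
\end{equation}

\smallskip
\emph{Step 4: conclusion.} For $|s|<\delta$, let $Z_s=Z\cap B_\rho\cap\{x\cdot e'=s\}$ and let $h(s)$ be its length. By \eqref{thin}, $Z_0=\{0\}$, and if $\delta$ is small all the $Z_s$ lie in a compact subset of $U$. By Lemma \ref{injective}\,(3), if $h(s)>0$ then $Z_s$ is a segment with endpoints in $\Gamma$ and all other points in $\Int Z$. Hence $h$ is lower semicontinuous. It is upper semicontinuous because $Z$ is closed. For the same reasons, the endpoints of $Z_s$ depend continuously on $s$ in $\{h>0\}$. They are regular points, by \eqref{cone}.

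If $h(s)=\lambda$, the upper endpoint of $Z_s$ is a zero of $R_{\lambda e}$. By \eqref{bound} and the intermediate value theorem, $\{h>0\}$ has finitely many components. After reducing $\delta$, on each of the intervals $(-\delta,0)$ and $(0,\delta)$ either $h>0$ or $h\equiv0$.

Suppose that $h\equiv0$ on one of these intervals, and let $y\in Z_s$ for some $s$ in it. Near $y$ the set $Z$ has no interior, so it is contained in $S$. There the two sheets are the single-valued continuous fields $\sigma$ and $-\sigma\circ\Phi^{-1}$, and both vanish exactly on $S$. The corresponding fields $\xi^i$ satisfy $\operatorname{curl}\xi^i=0$ and $\Div\sigma^i=1$ outside the Lipschitz graph $\gamma$, hence across it by continuity. So they are the gradients of two weak solutions of $\Delta_pv=1$. By (B) and Step 1, Lemma \ref{stable} applies: any neighbourhood of $y$ contains a zero of $R_{\lambda e}$ for all small $\lambda$. By \eqref{bound} there are at most $M$ such points $y$. Reducing $\delta$ again, we get $Z_s=\emptyset$ on this interval.

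Since $0$ is not isolated in $\Gamma$, $h$ is positive on at least one of the two intervals. If it is positive on exactly one, $Z$ is the region between two arcs issuing from $0$ and made, apart from $0$, of regular points. They are tangent to the same half-line, because $\eps$ is arbitrary in \eqref{thin}. This is a cusp. If $h$ is positive on both intervals, $Z$ separates $\Omega$ near $0$ into an upper and a lower part. The restriction of $\xi$ to either part has a one-sided blow-up, so its boundary is an analytic arc by Proposition \ref{regular}. The two arcs meet only at $0$, where both have horizontal tangent. This is a double point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{critical}]
We have $u\in C^1(D)$ by \cite{DiB,T}, so Theorem \ref{Mth} applies to $-u$. The equation prevents the critical set from having interior points. Thus it coincides with $\Gamma$ and only cases (1) and (3) occur, which is the first assertion.

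Under the further assumptions, $u>0$ in $D$ by the strong maximum principle \cite{V}. On a critical curve $u$ is a positive constant, so the curve is compact, hence an analytic Jordan curve. It encloses a region $G\subseteq D$, and the divergence theorem gives
\[
|G|=-\int_{\partial G}|\nabla u|^{p-2}\,\nabla u\cdot\nu=0,
\]
which is absurd. So all critical points are isolated. If $\partial D$ is $C^2$, then $u\in C^1(\overline D)$ by \cite{Lie}, and $\nabla u\ne0$ on $\partial D$ by Hopf's lemma \cite{V}. The critical set is then compact, hence finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{contact}]
The function $u$ satisfies \eqref{equation}, and $\Omega$ is dense in $D\setminus\Lambda$. Hence every $z\in D\cap\partial\Lambda$ belongs to $\Gamma$. In each of the five cases of Theorem \ref{Mth}, $u$ is constant on $Z$ near $z$, so $Z=\Lambda$ there. The finiteness statements follow by a covering argument.
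\end{proof}

\appendix

\section{Analyticity for the hodograph equation}

Let $q>1$ and $\mathcal Lv=v_{\tau\tau}+(q/\tau)\,v_\tau$. The next estimate uses Kruzhkov's device of doubling one variable \cite{Kr}. No boundary condition is needed at $\tau=0$, because $\mathcal L$ annihilates the unbounded function $\tau^{1-q}$.

\begin{lemma}\label{kruzhkov}
Let $\tau_0>0$ and $Q=\{|s-s_0|<r,\ |\tau-\tau_0|<r,\ \tau>0\}$. Let $\beta:Q\to[1/\kappa,\kappa]$, and let $v\in C^2(Q)$ satisfy
\[
|v|\le M,\qquad|\mathcal Lv+\beta\,v_{ss}|\le\kappa\,\Big(\frac M{r^2}+\frac{v_s^2}M\Big).
\]
Then $|v_s(s_0,\tau_0)|\le C(q,\kappa)\,M/r$.
\end{lemma}

\begin{proof}
We may take $r=M=1$ and $s_0=0$. Let $\omega(h)=a^{-1}\log(1+Lh)$, so that $\omega''=-a\,\omega'^2$. Given $a$, choose $L$ so large that $\omega(h_0)=2$ for some $h_0\le1/4$, with $\omega'\ge1$ on $[0,h_0]$. For $\eps>0$ consider
\[
w=v(s,\tau)-v(s',\tau)-\omega(s-s')-8s^2-8(\tau-\tau_0)^2-\eps\,\tau^{1-q}
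\]
in the region $|s|\le1/2$, $0\le s-s'\le h_0$, $|\tau-\tau_0|\le1/2$, $\tau>0$. We have $w\le0$ on its boundary and for $\tau$ near $0$. At an interior maximum point, $v_s(s,\tau)=\omega'+16s$ and $v_s(s',\tau)=\omega'$. Since $\mathcal L(\tau-\tau_0)^2\le2+2q$, at such a point
\[
0\ge\mathcal Lw+\beta(s,\tau)\,w_{ss}+\beta(s',\tau)\,w_{s's'}\ge\Big(\frac{2a}\kappa-C(q,\kappa)\Big)\,\omega'^2 .
\]
This is impossible if $a=a(q,\kappa)$ is large. So $w\le0$, and letting $\eps\downarrow0$ we get $v_s(0,\tau_0)\le\omega'(0)$. The same argument applies to $-v$.
\end{proof}

We now iterate this estimate by the classical method of majorants, as in \cite{F}.

\begin{lemma}\label{app}
Let $b$ be real analytic on $\R$ with $b'>0$. Let $\theta$ be a bounded smooth solution of $\mathcal L\theta+(b(\theta))_{ss}=0$ in $Q_\delta=(-\delta,\delta)\times(0,\delta)$. Then, near the origin, $\theta$ is $C^1$ up to $\tau=0$ and $\theta(\cdot,0)$ is analytic. Two such solutions with the same trace coincide near the origin.
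\end{lemma}

\begin{proof}
By Lemma \ref{kruzhkov} with $\beta=b'(\theta)$, after reducing $\delta\le1$ we have $|\theta_s|\le C_1$ in $Q_\delta$. On the range of $\theta$ we have $|b^{(m)}|\le C_2^m\,m!$ for $m\ge1$. Let $d=\delta-\max\{|s|,\tau\}$. We claim that, if $K$ is large and $\delta$ is further reduced,
\begin{equation}\label{majorant}
|\partial_s^k\theta|\le C_1\Big(\frac Kd\Big)^{k-1}\frac{k!}{k^2}\qquad\text{in $Q_\delta$, for all }k\ge1.
\end{equation}
The constants $C_i$ below do not depend on $k$, $K$ or $\delta$.

Assume \eqref{majorant} up to order $k$, and let $v=\partial_s^k\theta$. Then
\[
\mathcal Lv+b'(\theta)\,v_{ss}=-(k+2)\,b''(\theta)\,\theta_s\,v_s-T,
\]
where
\[
T=(k+2)!\sum_{m=2}^{k+2}\frac{b^{(m)}(\theta)}{m!}\sum_{\substack{j_1+\dots+j_m=k+2\\1\le j_i\le k}}\ \prod_{i=1}^m\frac{\partial_s^{j_i}\theta}{j_i!}.
\]
Fix a point of $Q_\delta$, let $d$ denote its value there, and let $Q$ be the box of Lemma \ref{kruzhkov} centred at that point, with $r=d/(k+1)$. Recall that
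\[
\sum_{j_1+\dots+j_m=n}(j_1\cdots j_m)^{-2}\le16^m\,n^{-2},\qquad(1+1/k)^k\le3.
\]
If $K\ge32\,C_1C_2$, it follows that in $Q$
\[
|v|\le3C_1\Big(\frac Kd\Big)^{k-1}\frac{k!}{k^2}=:M_1,\qquad|T|\le C_3\Big(\frac Kd\Big)^kk!=:M_2.
\]
Since $(k+2)\,r\le2$, Lemma \ref{kruzhkov} applies with $M=M_1+r^2M_2$ and with $\kappa$ independent of $k$. At the chosen point it gives
\[
|\partial_s^{k+1}\theta|\le C_4\Big(\frac1K+\delta\Big)\Big(\frac Kd\Big)^k\frac{(k+1)!}{(k+1)^2}.
\]
This proves \eqref{majorant}, provided $C_4(1/K+\delta)\le C_1$.

For $\tau<\delta/2$, the functions $\theta(\cdot,\tau)$ therefore extend holomorphically to a fixed complex disc $|s|<3\delta_1$. If $\delta_1$ is small, their values lie in a compact convex set near which $b$ is holomorphic. In particular $(b(\theta))_{ss}$ is bounded for $|s|\le2\delta_1$. From $(\tau^q\theta_\tau)_\tau=-\tau^q(b(\theta))_{ss}$ we see that $\tau^q\theta_\tau$ has a limit as $\tau\downarrow0$. The limit is zero, because $\theta$ is bounded and $q>1$. Thus
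\[
\theta(s,\tau)=\theta(s,0)-\int_0^\tau\!\!\int_0^{\tau'}\Big(\frac{\tau''}{\tau'}\Big)^q\,\big(b(\theta)\big)_{ss}(s,\tau'')\,d\tau''\,d\tau',
\]
first for real and then for complex $s$. This gives the $C^1$ regularity and the analyticity of the trace.

Finally, let $\tilde\theta$ be a second solution with the same trace, and set $m(\varrho,\tau)=\max_{|s|\le\varrho}|\theta-\tilde\theta|$, with $s$ complex. By Cauchy's estimates,
\[
m(\varrho,\tau)\le\frac C{h^2}\int_0^\tau\!\!\int_0^{\tau'}m(\varrho+h,\tau'')\,d\tau''\,d\tau'\qquad\text{if }\varrho+h\le2\delta_1.
\]
Iterating $j$ times with $h=\delta_1/j$ gives $m(\delta_1,\tau)\le C\,(Cj^2\tau^2/\delta_1^2)^j/(2j)!$. For small $\tau$ the right hand side tends to $0$ as $j\to\infty$.
\end{proof}

\end{document}
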